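\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}

\theoremstyle{remark}
\newtheorem{step}{Step}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{restate}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\title{Quasi-isometries of lamplighters over groups with infinitely many ends}
\author{Claude}
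\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lamplighter group is a wreath product $F \wr H$ with $F$ finite and non-trivial. For finitely presented $H$, these groups were classified up to quasi-isometry by Eskin--Fisher--Whyte when $H$ has two ends and by Genevois--Tessera when $H$ has one end. We settle the remaining case. If $H$ has infinitely many ends, the quasi-isometry class of $F \wr H$ determines, and is determined by, the quasi-isometry class of $H$ and the set of primes dividing $|F|$. In particular the lamplighters with lamps $\ZZ/2$ and $\ZZ/3$ over a non-abelian free group are not quasi-isometric. We also show that every quasi-isometry descends to the base groups, and that quasi-isometric lamplighters over non-elementary virtually free groups are commable.
\end{abstract}

\maketitle

\section{Results}

Given a non-trivial finite group $F$ and a finitely generated group $H$, the \textbf{lamplighter group} over $H$ is $F \wr H = (\bigoplus_H F) \rtimes H$. We think of an element as a configuration of lamps on $H$ together with the position of a lamplighter. As observed by Erschler \cite{Ers00}, the geometry of $F \wr H$ depends on $F$ only through its order. The classification problem asks how much of $|F|$ and of $H$ is remembered by the quasi-isometry class.

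For finitely presented $H$ the known answers are sorted by the number of ends. Eskin, Fisher and Whyte \cite{EFW13} proved by coarse differentiation that $F \wr \ZZ$ and $F' \wr \ZZ$ are quasi-isometric exactly when $|F|$ and $|F'|$ are powers of a common integer. This covers all two-ended groups. Genevois and Tessera \cite{GT24} classified lamplighters over one-ended finitely presented groups, by showing that quasi-isometries coarsely permute the cosets of $H$. The case of infinitely many ends was left open, even for $\ZZ/2 \wr \FF_2$ and $\ZZ/3 \wr \FF_2$ where $\FF_2$ is free of rank $2$, and we know of no later solution. This is the case treated here.

\begin{alphtheorem}\label{thm:classification}
Let $F, F'$ be non-trivial finite groups and let $H, H'$ be finitely presented groups. Assume that $H$ has infinitely many ends. Then $F \wr H$ and $F' \wr H'$ are quasi-isometric if and only if
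\begin{enumerate}
\item $H$ and $H'$ are quasi-isometric, and
\item $|F|$ and $|F'|$ have the same prime divisors.
\end{enumerate}
\end{alphtheorem}

The sufficiency of the two conditions was known \cite{GT24}. Their necessity is new.

\begin{corollary}
No two of the groups $\ZZ/2 \wr \FF_2$, $\ZZ/3 \wr \FF_2$ and $\ZZ/6 \wr \FF_2$ are quasi-isometric.
\end{corollary}

Together with \cite{EFW13} and \cite{GT24}, Theorem~\ref{thm:classification} completes the quasi-isometric classification of lamplighters over finitely presented groups. It rests on a description of the quasi-isometries themselves. Write $\pi$ for the projection of a lamplighter group to its base.

\begin{alphtheorem}\label{thm:fibred}
Let $H, H'$ be finitely presented groups with infinitely many ends. For every quasi-isometry $\varphi : F \wr H \to F' \wr H'$ there is a quasi-isometry $g : H \to H'$ such that $\pi \circ \varphi$ is at bounded distance from $g \circ \pi$. This distance and the constants of $g$ are bounded in terms of the groups and the constants of $\varphi$.
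\end{alphtheorem}

\begin{remark}
Unlike in the one-ended case, cosets of $H$ need not be preserved. Let $o$ be a vertex of the Cayley tree of $\FF_2$. The map $(c,v) \mapsto (c + c(o) \mathbf 1_{]o,v]}, v)$ is a bilipschitz bijection of $\ZZ/n \wr \FF_2$. When $c(o) \neq 0$, the image of the coset $\{c\} \times \FF_2$ is not within bounded distance of any coset. So the method of \cite{GT24} does not apply.
\end{remark}

Following Cornulier \cite{Cor15}, two locally compact groups are \textbf{commable} if they are linked by a finite chain of continuous proper homomorphisms with cocompact image, pointing either way. Carette \cite{Car18} proved that the groups quasi-isometric to a bushy tree form a single commability class. For lamplighters over such groups, quasi-isometry and commability again agree.

\begin{alphtheorem}\label{thm:commable}
Let $H,H'$ be finitely generated virtually free groups which are not virtually cyclic. The following are equivalent:
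\begin{enumerate}
\item $F \wr H$ and $F' \wr H'$ are commable;
\item $F \wr H$ and $F' \wr H'$ are quasi-isometric;
\item $|F|$ and $|F'|$ have the same prime divisors.
\end{enumerate}
\end{alphtheorem}

\subsection{Groups quasi-isometric to a lamplighter}
Le Boudec \cite{LB21} found finitely generated simple groups quasi-isometric to lamplighters over free groups. Thus a group in such a quasi-isometry class need not resemble a wreath product algebraically. Theorem~\ref{thm:fibred} shows that the action on a tree does survive.

\begin{alphcorollary}\label{cor:rigidity}
Let $\Gamma$ be a finitely generated group quasi-isometric to $F \wr \FF_2$. Then $\Gamma$ is the fundamental group of a finite graph of infinite locally finite groups in which all edge inclusions have finite index.
\end{alphcorollary}

Theorem~\ref{thm:commable} draws on the treatment of edge-indexed graphs in \cite{Car18}. There, blowing up and sliding edges leads through non-unimodular groups and changes the indices. On the other hand the primes dividing the indices survive deformations, and counting lifts of edges turns this into an obstruction. We use the first half of this idea. Sliding lamps across a blown-up loop changes the exponent of a prime in $|F|$ (Section~\ref{sec:constructions}). Our obstruction resembles the second half: a quasi-isometry attaches an integer index to each branch of $H$, and counting lifts shows that it cannot create a prime (Section~\ref{sec:primes}).

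No group action is available to define these indices. They come from Theorem~\ref{thm:fibred}, which is proved in Sections~\ref{sec:drift} and~\ref{sec:fibred} by a separate argument based on concentration of measure. Section~\ref{sec:outline} reduces the results above to their main ingredients, and Section~\ref{sec:prelim} collects background. Finite presentability is used for accessibility and in Lemma~\ref{lem:one_ended}, and we make no claim about other base groups.

\section{Detailed outline}\label{sec:outline}

If $Y$ is a Cayley graph of $H$ and $n = |F|$, then $F \wr H$ has a Cayley graph $L_n(Y)$ which depends only on $n$ and $Y$ (Section~\ref{sec:graphs}). We state the main steps for these graphs. Throughout, $Y$ and $Y'$ are Cayley graphs of finitely presented groups $H$ and $H'$, and $n,m \geq 2$.

\subsection{Constructions}

\begin{restate}{Proposition~\ref{prop:qi}}
If $H, H'$ are non-amenable and quasi-isometric, and $n,m$ have the same prime divisors, then $L_n(Y)$ and $L_m(Y')$ are quasi-isometric.
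\end{restate}

\begin{restate}{Proposition~\ref{prop:commable}}
If $H,H'$ are virtually free but not virtually cyclic, and $|F|, |F'|$ have the same prime divisors, then $F \wr H$ and $F' \wr H'$ are commable.
\end{restate}

\subsection{Obstructions}
Suppose that $H'$ has infinitely many ends, so that it acts on a tree $T'$ with finite edge stabilizers. A quasi-isometry $\varphi : L_n(Y) \to L_m(Y')$ then gives a map $\theta : L_n(Y) \to T'$, which records where the lamplighter of the image stands. The central estimate says that changing lamps has a sublinear effect on $\theta$.

\begin{restate}{Proposition~\ref{prop:drift}}
Assume that $H$ has exponential growth. If $P,Q \in L_n(Y)$ have the same position, then $d(\theta P, \theta Q) = O(d(P,Q)^{5/6})$.
\end{restate}

Informally, a lamplighter reaches $N$ lamps within distance $O(\log N)$. In the image, the states of these lamps must be stored near $\theta P$. If $\theta Q$ were far from $\theta P$, this information would have to be carried along, and that takes a number of steps proportional to $N$.

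In Section~\ref{sec:fibred} we apply the estimate to $\varphi$ and to its inverse, and use tripods to improve sublinear to bounded. This proves Theorem~\ref{thm:fibred}, and also the following.

\begin{restate}{Proposition~\ref{prop:ends}}
If $L_n(Y)$ and $L_m(Y')$ are quasi-isometric and $H'$ has infinitely many ends, then so does $H$.
\end{restate}

The last step is the count of lifts.

\begin{restate}{Proposition~\ref{prop:primes}}
If $H, H'$ have infinitely many ends and $L_n(Y)$ is quasi-isometric to $L_m(Y')$, then every prime dividing $n$ divides $m$.
\end{restate}

Groups with infinitely many ends are non-amenable, so Proposition~\ref{prop:qi} gives the sufficiency in Theorem~\ref{thm:classification}. For the necessity, both groups have infinitely many ends by Proposition~\ref{prop:ends}, they are quasi-isometric by Theorem~\ref{thm:fibred}, and Proposition~\ref{prop:primes} applies in both directions. Commable compactly generated groups are quasi-isometric, so Theorem~\ref{thm:commable} follows from Theorem~\ref{thm:classification} and Proposition~\ref{prop:commable}.

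\subsection{Proof of Corollary~\ref{cor:rigidity}}
Let $Y$ be the Cayley tree of $\FF_2$ and let $n = |F|$. The group $\Gamma$ quasi-acts on $L_n(Y)$ by uniform quasi-isometries $\varphi_\gamma$, and $\gamma \mapsto \varphi_\gamma(P)$ is a quasi-isometry for any vertex $P$. By Theorem~\ref{thm:fibred} this descends to a cobounded quasi-action on $Y$. A cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on such a tree \cite[Theorem~1]{MSW03}. We obtain a cocompact action of $\Gamma$ on a locally finite tree, without inversions after subdividing. For a vertex $t$ and a subset $\Omega \subset \Gamma$, the set $\Omega t$ is bounded if and only if the points $\varphi_\gamma(P)$ with $\gamma \in \Omega$ have bounded positions.

The fibres of $\pi$ are infinite, so $\gamma t$ lies in one finite ball for infinitely many $\gamma$. Hence the stabilizer $\Gamma_t$ is infinite. A finitely generated subgroup of $\Gamma_t$ gives a coarsely connected subset of $L_n(Y)$ with bounded positions. Such a set is finite by Lemma~\ref{lem:distance}\eqref{item:path}, so $\Gamma_t$ is locally finite. Edge stabilizers have finite index in vertex stabilizers because the tree is locally finite. \qed

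\section{Preliminaries}\label{sec:prelim}

\subsection{Lamplighter graphs}\label{sec:graphs}
We identify a graph with its vertex set, and write $B(v,r)$ for closed balls. For a set $A$, let $C_n(A)$ be the group of finitely supported functions $A \to \ZZ/n$. The graph $L_n(Y)$ has vertex set $C_n(Y) \times Y$. A vertex $(c,v)$ has \textbf{configuration} $c$ and \textbf{position} $\pi(c,v) = v$. An edge either moves $v$ to a neighbour or changes the value of $c$ at $v$. The group $C_n(Y)$ acts isometrically by $(c,v) + \xi = (c + \xi, v)$.

\begin{lemma}\label{lem:distance}
Let $P = (c,v)$ and $Q = (c',v')$ be vertices of $L_n(Y)$.
\begin{enumerate}
\item \label{item:path} The positions along a path of length $\ell$ from $P$ to $Q$ form a connected set of at most $\ell + 1$ vertices, which contains $\supp(c - c')$. Moreover $\ell \geq |\supp(c-c')|$.
\item \label{item:hull} If a connected set $S \subset Y$ contains $v$, $v'$ and $\supp(c-c')$, then $P$ and $Q$ are joined by a path with positions in $S$, and $d(P,Q) \leq 4|S|$.
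\end{enumerate}
\end{lemma}
\begin{proof}
The first part is immediate. For the second we may assume $S$ finite. Walk around a spanning tree of $S$ while adjusting the lamps, and then walk to $v'$.
\end{proof}

A \textbf{$K$-quasi-isometry} is a $K$-Lipschitz map $\varphi$ with a $K$-Lipschitz map $\psi$ in the opposite direction such that $\psi\varphi$ and $\varphi\psi$ move points by at most $K$. It satisfies $d(\varphi P, \varphi Q) \geq d(P,Q)/K - 2$. Every quasi-isometry between the vertex sets of connected graphs is of this form.

Constants implicit in $O(\cdot)$ depend only on $K$, $n$, $m$, the graphs $Y,Y'$, and the choices made for them in Lemma~\ref{lem:tree}. They never depend on a configuration or a position.

\subsection{Groups with infinitely many ends}
The \textbf{tripod} is the tree made of three copies of $\NN$ glued at $0$. We write $|s|$ for the distance from $s$ to $0$.

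\begin{lemma}\label{lem:tree}
Suppose that $H$ has infinitely many ends. There are an $H$-tree $T$ and an equivariant Lipschitz map $\tau : Y \to T$ with the following properties.
\begin{enumerate}
\item \label{item:cuts} For each edge $e$ of $T$ there is a set $\Sigma_e \subset Y$ of diameter $O(1)$, with $\tau(\Sigma_e)$ within $O(1)$ of $e$, which meets every path whose endpoints are sent by $\tau$ to different sides of $e$.
\item \label{item:pieces} There is a finite list of subgroups, each either finite or finitely presented and one-ended, and for each vertex $t$ of $T$ a left coset $Y_t$ of one of them, such that $v \in Y_{\tau(v)}$ for all $v$, and $d(Y_t,Y_{t'}) = O(1)$ for adjacent $t,t'$.
\item \label{item:tripod} There is a Lipschitz map $r$ from the tripod to $Y$, with $r(0) = 1$, such that $\tau \circ r$ is a quasi-isometric embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
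By the theorems of Stallings and Dunwoody \cite{Dun85}, $H$ acts cocompactly and without inversions on a tree $T$ with finite edge stabilizers, and with vertex stabilizers that are finitely presented and have at most one end. Choose representatives $t_1, \ldots, t_k$ of the vertex orbits and put $\tau(h) = ht_1$.

\eqref{item:cuts} Let $\Sigma_e$ consist of the endpoints of those edges of $Y$ whose images are separated by $e$. The edge $\{h,hs\}$ is of this kind when $h^{-1}e$ lies on $[t_1, st_1]$. This happens for finitely many $h$, since edge stabilizers are finite. The bounds are uniform because there are finitely many orbits of edges.

\eqref{item:pieces} Put $Y_{ht_i} = hH_{t_i}$, and use cocompactness again.

\eqref{item:tripod} The finitely generated group $H$ fixes no vertex, so it contains a hyperbolic element $h$. The stabilizer of the axis of $h$ is virtually cyclic, so some $x \in H$ sends an end of the axis to a third end of $T$. Replacing $h$ by $h^{-1}$ if necessary, the sequences $h^i$, $h^{-i}$ and $xh^i$, for $i \geq 1$, project to quasi-geodesic rays with three distinct ends. Take them as the legs of $r$.
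\end{proof}

\subsection{Concentration}
For the uniform measure and the Hamming distance on $(\ZZ/n)^N$, every subset $A$ satisfies
\begin{equation}\label{eq:talagrand}
\PP(A) \cdot \PP\big(d(\xi,A) \geq s\big) \leq e^{-s^2/N} \qquad (s \geq 0),
\end{equation}
see \cite[Proposition~2.1.1]{Tal95}. It is known that concentration passes to maps into trees \cite{Fun09}. We need the following form, in which the tree need not be locally finite.

\begin{lemma}\label{lem:concentration}
Let $f$ be a $\lambda$-Lipschitz map from $(\ZZ/n)^N$ to the vertices of a tree $T$. There is a vertex $t$ such that for all $\rho > 0$,
\[ \PP\big(d(f(\xi),t) > \rho\big) \leq 6 e^{-\rho^2/\lambda^2 N}. \]
\end{lemma}
\begin{proof}
Let $t$ minimize the mean distance to $f(\xi)$. Each component of $T \setminus \{t\}$ then contains $f(\xi)$ with probability at most $1/2$. Consider the finitely many components of positive probability, and merge the two lightest as long as at least four remain. We end with at most three unions of components, each of probability at most $1/2$. If $G$ is one of them, then $A = f^{-1}(T \setminus G)$ has probability at least $1/2$. When $f(\xi) \in G$ and $d(f(\xi),t) > \rho$ we have $d(\xi,A) \geq \rho/\lambda$, so \eqref{eq:talagrand} concludes.
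\end{proof}

\section{Sliding lamps}\label{sec:constructions}

The next statement is from \cite{GT24}. We recall its short proof.

\begin{prop}\label{prop:qi}
If $H, H'$ are non-amenable and quasi-isometric, and $n,m$ have the same prime divisors, then $L_n(Y)$ and $L_m(Y')$ are quasi-isometric.
\end{prop}
\begin{proof}
Write $n = \prod p^{a_p}$ and $m = \prod p^{b_p}$, and let $g : Y \to Y'$ be a quasi-isometry. A quasi-isometry between non-amenable graphs of bounded degree is at bounded distance from a bijection \cite{Why99}. So for each $p$ dividing $n$ there is a bijection $Y \times \{1, \ldots, a_p\} \to Y' \times \{1, \ldots, b_p\}$ whose first coordinate is at bounded distance from $g$.

Identify the pointed set $\ZZ/n$ with $\prod (\ZZ/p)^{a_p}$, and likewise for $m$. Transporting lamps along the bijections gives a bijection $\alpha : C_n(Y) \to C_m(Y')$. A change of $c$ at $v$ changes $\alpha(c)$ only within bounded distance of $g(v)$, and symmetrically for $\alpha^{-1}$. Hence $(c,v) \mapsto (\alpha(c), g(v))$ is a quasi-isometry.
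\end{proof}

Over a tree, the moves of \cite{Car18} make this transport equivariant.

\begin{lemma}\label{lem:slide}
Let $T$ be the $d$-regular tree with $d \geq 5$, and let $p$ be a prime dividing $n$. Then $\Aut L_n(T)$ and $\Aut L_{np}(T)$ are commable.
\end{lemma}
\begin{proof}
View $T$ as the universal cover of the edge-indexed graph with one vertex and two loops, indexed $(1,2)$ and $(1,d-4)$. In other words, orient and colour the edges so that each vertex has one outgoing and two incoming red edges, and one outgoing and $d-4$ incoming blue edges. The group $G$ of automorphisms preserving this structure is closed and vertex-transitive. Following the outgoing red edge defines a $G$-equivariant map $f : T \to T$ which is exactly two-to-one.

Let $\Lambda = (C_{n/p}(T) \times C_p(T)) \rtimes G$, a locally compact group in which $G$ is open. It acts transitively, with compact open stabilizers, on the set of triples $(c_1,c_2,v)$ in $C_{n/p}(T) \times C_p(T) \times T$. We put two invariant graph structures on this set. In both, $v$ may move to a neighbour. In the first, one may also change the pair $(c_1(v), c_2(v))$, and the graph is $L_n(T)$. In the second, one may change the value $c_1(v)$ together with the two values of $c_2$ on $f^{-1}(v)$, and the graph is $L_{np}(T)$. This gives continuous proper homomorphisms with cocompact image
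\[ \Aut L_n(T) \leftarrow \Lambda \rightarrow \Aut L_{np}(T). \qedhere \]
\end{proof}

\begin{prop}\label{prop:commable}
If $H,H'$ are virtually free but not virtually cyclic, and $|F|, |F'|$ have the same prime divisors, then $F \wr H$ and $F' \wr H'$ are commable.
\end{prop}
\begin{proof}
For some $k \geq 3$ the free group $\FF_k$ has finite index $i$ in $H$ and finite index $i'$ in $H'$. Then $F \wr H$ contains $F^i \wr \FF_k$ with finite index. The latter is a cocompact lattice in $\Aut L_n(T)$, where $n = |F|^i$ and $T$ is the $2k$-regular tree. Similarly $F' \wr H'$ is commable to $\Aut L_m(T)$ with $m = |F'|^{i'}$. Since $n$ and $m$ have the same prime divisors, repeated use of Lemma~\ref{lem:slide} links both groups to $\Aut L_{nm}(T)$.
\end{proof}

\section{Sublinear drift}\label{sec:drift}

\begin{notation}
From now on $\varphi : L_n(Y) \to L_m(Y')$ is a $K$-quasi-isometry with quasi-inverse $\psi$, and $H'$ has infinitely many ends. The objects given by Lemma~\ref{lem:tree} for $H'$ are denoted $T', \tau', \Sigma'_e, r'$. We set
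\[ \theta = \tau' \circ \pi \circ \varphi : L_n(Y) \to T', \]
which is $O(1)$-Lipschitz.
\end{notation}

In this section $H$ has exponential growth. Fix $v \in Y$, list the vertices of $Y$ by increasing distance from $v$, and let $X_j$ consist of the first $j^6$ of them. By exponential growth, $X_j \subset B(v, O(\log j))$ for $j \geq 2$.

Let $P$ have position $v$. If $\xi, \xi' \in C_n(X_j)$ differ at one vertex, then $d(P+\xi,P+\xi') = O(\log j)$. Lemma~\ref{lem:concentration} therefore provides a vertex $t_j(P)$ of $T'$ such that, for $\xi$ uniform in $C_n(X_j)$,
\begin{equation}\label{eq:centre}
\PP\big( d(\theta(P+\xi), t_j(P)) > j^4 \big) \leq \delta_j := 6 e^{-j^2/O(\log^2 j)}.
\end{equation}
Note that $j^6 \delta_j \to 0$. The next lemma compares the two sides of a random quadrilateral. Quadrilaterals also play a central role in \cite{EFW13}.

\begin{lemma}\label{lem:transport}
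Let $\varepsilon = 1/(64K^2)$. There is $j_0 = O(1)$ such that if $j \geq j_0$, and $P,Q$ have position $v$ and satisfy $d(P,Q) \leq \varepsilon j^6$, then $d(t_j(P), t_j(Q)) \leq 5j^4$.
\end{lemma}
\begin{proof}
Put $N = j^6$, and suppose that the conclusion fails for a large $j$. Let $e$ be a middle edge of $[t_j(P), t_j(Q)]$. The balls of radius $2j^4$ around $t_j(P)$ and $t_j(Q)$ lie on different sides of $e$. Let $W \subset Y'$ be the preimage under $\tau'$ of the side containing $t_j(P)$.

\begin{step}
Choosing a quadrilateral.
\end{step}
Let $\xi, \eta$ be independent and uniform in $C_n(X_j)$. For $0 \leq i \leq N$, let $\xi_i$ agree with $\eta$ on the first $i$ vertices of $X_j$ and with $\xi$ on the others. Each $\xi_i$ is uniform. By \eqref{eq:centre}, outside an event of probability at most $2(N+1)\delta_j$, we have
\begin{equation}\label{eq:hybrids}
d(\theta(P+\xi_i), t_j(P)) \leq j^4 \quad\text{and}\quad d(\theta(Q+\xi_i), t_j(Q)) \leq j^4 \quad \text{for all } i.
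\end{equation}
The size of $\supp(\xi - \eta)$ is at most $N$ and has mean at least $N/2$, so it is at least $N/4$ with probability at least $1/3$. As $j$ is large, we may fix $\xi,\eta$ satisfying both this bound and \eqref{eq:hybrids}. Write
\begin{align*}
\varphi(P+\xi) &= (a,y), & \varphi(Q+\xi) &= (b,z), \\
\varphi(P+\eta) &= (a',y'), & \varphi(Q+\eta) &= (b',z').
\end{align*}
Since $d(P+\xi,P+\eta) \geq N/4$, we have
\begin{equation}\label{eq:long}
d\big((a,y),(a',y')\big) \geq \frac{N}{4K} - 2.
\end{equation}

\begin{step}
Locating the lamps that change.
\end{step}
Join consecutive points $\varphi(P+\xi_i)$ by geodesics, each of length $O(\log j)$. By \eqref{eq:hybrids}, the positions along the resulting path are sent by $\tau'$ within $j^4 + O(\log j) \leq 2j^4$ of $t_j(P)$. They therefore lie in $W$. So $y,y' \in W$ and $a = a'$ outside $W$. The same argument for $Q$ shows that $z,z' \notin W$ and $b = b'$ on $W$. Consequently
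\begin{equation}\label{eq:support}
\supp(a - a') \subset \supp(a-b) \cup \supp(a'-b').
\end{equation}

\begin{step}
Contradiction.
\end{step}
We have $d(P+\xi,Q+\xi) = d(P,Q) \leq \varepsilon N$. So the positions along a geodesic from $(a,y)$ to $(b,z)$ form a connected set $S$ of at most $K\varepsilon N + 1$ vertices, containing $y$ and $\supp(a-b)$. It meets $\Sigma'_e$, because $y \in W$ and $z \notin W$. Define $S'$ in the same way from $(a',y')$ and $(b',z')$.

Both $S$ and $S'$ meet $\Sigma'_e$, so $S \cup S'$ lies in a connected set of $2K\varepsilon N + O(1)$ vertices. This set contains $y$ and $y'$, and by \eqref{eq:support} it contains $\supp(a-a')$. Lemma~\ref{lem:distance}\eqref{item:hull} gives
\[ d\big((a,y),(a',y')\big) \leq 8K\varepsilon N + O(1) = \frac{N}{8K} + O(1), \]
which contradicts \eqref{eq:long} for large $j$.
\end{proof}

The centre $t_j(P)$ only describes typical perturbations of $P$. We reach $P$ itself by descending through the scales.

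\begin{prop}\label{prop:drift}
Assume that $H$ has exponential growth. If $P,Q \in L_n(Y)$ have the same position, then $d(\theta P, \theta Q) = O(d(P,Q)^{5/6})$.
\end{prop}
\begin{proof}
Let $v$ be the common position. Every $\zeta \in C_n(X_{j+1} \setminus X_j)$ satisfies $d(P, P+\zeta) = O(j^5 \log j)$. Enlarge $j_0$ so that for all $j \geq j_0$ this is at most $\varepsilon j^6$, and $\delta_j < 1/2$.

Let $j \geq j_0$. A uniform element of $C_n(X_{j+1})$ is a sum $\zeta + \xi$, with $\zeta$ uniform in $C_n(X_{j+1} \setminus X_j)$ and $\xi$ an independent uniform element of $C_n(X_j)$. For every $\zeta$, Lemma~\ref{lem:transport} gives $d(t_j(P+\zeta), t_j(P)) \leq 5j^4$. By \eqref{eq:centre} applied to $P + \zeta$, the point $\theta(P+\zeta+\xi)$ is within $6j^4$ of $t_j(P)$ with probability more than $1/2$. It is also within $(j+1)^4$ of $t_{j+1}(P)$ with probability more than $1/2$. Hence
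\[ d(t_j(P), t_{j+1}(P)) = O(j^4). \]
Moreover $d(\theta P, t_{j_0}(P)) = O(1)$, because $d(P,P+\xi) = O(1)$ for all $\xi \in C_n(X_{j_0})$. Summing, we get $d(\theta P, t_j(P)) = O(j^5)$ for all $j \geq j_0$, and likewise for $Q$.

Now assume $P \neq Q$ and take the least $j \geq j_0$ with $d(P,Q) \leq \varepsilon j^6$. By Lemma~\ref{lem:transport}, $d(\theta P,\theta Q) = O(j^5) = O(d(P,Q)^{5/6})$.
\end{proof}

\section{From sublinear to bounded}\label{sec:fibred}

\subsection{One-ended pieces}
The following is a weak form of the embedding theorem of \cite{GT24}, and has a short direct proof.

\begin{lemma}\label{lem:one_ended}
Fix a finitely presented one-ended subgroup $Z \leq H$. The sets $\theta(\{c\} \times hZ)$, for $c \in C_n(Y)$ and $h \in H$, have diameter $O(1)$, where constants may also depend on $Z$.
\end{lemma}
\begin{proof}
Identify $Z$ with the vertex set of its Cayley $2$-complex for a fixed finite presentation. The map $f(x) = \varphi(c,hx)$ is $O(1)$-Lipschitz, and a set whose image has diameter $O(1)$ itself has diameter $O(1)$. Let $x_1,x_2 \in Z$ have distinct images under $\tau'\pi f$, and let $e$ be a middle edge between these images.

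Say that an edge of $Z$ \emph{switches} if $\tau'\pi f$ sends its endpoints to different sides of $e$. Partition the switching edges by the equivalence relation generated by lying on a common $2$-cell. The boundary of a $2$-cell crosses an even number of switching edges, all in one class. By simple connectivity, every loop crosses each class an even number of times. A given path from $x_1$ to $x_2$ crosses some class $D$ an odd number of times. Hence every path from $x_1$ to $x_2$ crosses $D$.

Let $\hat D$ be the connected subgraph formed by $D$ and the boundaries of the $2$-cells containing an edge of $D$. The endpoints of a switching edge are sent by $\pi f$ within $O(1)$ of $\Sigma'_e$. So any two points of $f(\hat D)$ are joined by a path whose positions stay in one ball of radius $O(1)$. By Lemma~\ref{lem:distance}, $f(\hat D)$ has diameter $O(1)$, and therefore so does $\hat D$.

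Since $Z$ is one-ended and homogeneous, $x_1$ or $x_2$ is within $O(1)$ of $D$. Its image in $T'$ is then within $O(1)$ of $e$. As $e$ is a middle edge, the two images are $O(1)$ apart.
\end{proof}

\begin{prop}\label{prop:ends}
If $L_n(Y)$ and $L_m(Y')$ are quasi-isometric and $H'$ has infinitely many ends, then so does $H$.
\end{prop}
\begin{proof}
Amenability of finitely generated groups is a quasi-isometry invariant, so $H$ is non-amenable. It thus has exponential growth, and one or infinitely many ends. Suppose it has one end. Then Lemma~\ref{lem:one_ended} with $Z = H$, together with Proposition~\ref{prop:drift}, gives $d(\theta P,\theta Q) = O(d(P,Q)^{5/6})$ for all $P,Q$. Applied to $P = \psi(0,r'(0))$ and $Q = \psi(0,r'(s))$, this yields $|s| = O(|s|^{5/6})$ for all $s$ in the tripod, which is absurd.
\end{proof}

From now on $H$ also has infinitely many ends, and $T, \tau, r$ are given by Lemma~\ref{lem:tree}. Everything proved for $\varphi$ and $\theta$ applies to $\psi$ and $\sigma = \tau \circ \pi \circ \psi$.

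\begin{lemma}\label{lem:progress}
For all $c \in C_n(Y)$ and $v,w \in Y$,
\[ d(\tau v, \tau w) = O\big( d(\theta(c,v), \theta(c,w)) + d(v,w)^{5/6} + 1 \big). \]
\end{lemma}
\begin{proof}
Write $\varphi(c,v) = (a,y)$ and $\varphi(c,w) = (b,z)$. Then $\sigma(a,y)$ is within $O(1)$ of $\tau v$, and $\sigma(b,z)$ is within $O(1)$ of $\tau w$. We pass through the point $(b,y)$.

Since $d((a,y),(b,y)) \leq 2Kd(v,w)$, Proposition~\ref{prop:drift} for $\psi$ gives
\[ d(\sigma(a,y), \sigma(b,y)) = O(d(v,w)^{5/6}). \]
Next consider the cosets of Lemma~\ref{lem:tree}\eqref{item:pieces} attached to the vertices of the geodesic $[\tau' y, \tau' z]$. The first contains $y$, the last contains $z$, and consecutive ones are $O(1)$ apart. By Lemma~\ref{lem:one_ended}, each has image of diameter $O(1)$ under $\sigma(b,\cdot)$. Therefore
\[ d(\sigma(b,y), \sigma(b,z)) = O(d(\tau' y, \tau' z) + 1). \]
Finally $\tau' y = \theta(c,v)$ and $\tau' z = \theta(c,w)$.
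\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibred}}
Fix $v \in Y$. For $c \in C_n(Y)$, define a map from the tripod to $T'$ by
\[ f_c(s) = \theta(c, v\,r(s)). \]
It is $O(1)$-Lipschitz. By Lemma~\ref{lem:tree}\eqref{item:tripod} and Lemma~\ref{lem:progress},
\[ d(s,s') = O\big(d(f_c(s), f_c(s')) + d(s,s')^{5/6} + 1\big). \]
So $f_c$ is a quasi-isometric embedding with constants $O(1)$, and the three legs converge to three distinct ends of $T'$.

These ends do not depend on $c$. Indeed, for any other $\tilde c$, the distance between $(c,v\,r(s))$ and $(\tilde c, v\,r(s))$ is at most $d((c,v),(\tilde c,v)) + O(|s|)$. Proposition~\ref{prop:drift} shows that $d(f_c(s), f_{\tilde c}(s)) = o(|s|)$, whereas quasi-geodesic rays with distinct ends diverge linearly.

Let $t$ be the median of the three ends, and let $e$ be the edge leaving $t$ towards the first one. Neither depends on $c$. By the Morse lemma $d(f_c(0),t) = O(1)$. The edge $e$ separates the first end from the second, so there are adjacent points $s,s'$ of the tripod which $f_c$ sends to different sides of $e$. Then $d(f_c(s), f_c(0)) = O(1)$, and so $|s| = O(1)$. The positions of $\varphi(c,v\,r(s))$ and $\varphi(c,v\,r(s'))$ are $O(1)$ apart, and a geodesic between them meets $\Sigma'_e$. It follows that the position of $\varphi(c,v)$ is within $O(1)$ of $\Sigma'_e$, for every $c$.

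Thus $\pi\varphi(c,v)$ is within $O(1)$ of $g(v) := \pi\varphi(0,v)$. Symmetrically, $\pi\psi(c',y)$ is within $O(1)$ of $g'(y) := \pi\psi(0,y)$. The maps $g$ and $g'$ are $K$-Lipschitz. Their compositions are within $O(1)$ of the identity, since this holds for $\psi\varphi$ and $\varphi\psi$. \qed

\section{Indices and invariant primes}\label{sec:primes}

We keep the maps $\varphi, \psi, g, g'$. By Theorem~\ref{thm:fibred} there is $R = O(1)$ such that:
\begin{itemize}
\item every vertex of $Y'$ is within $R$ of $g(Y)$;
\item if $P$ has position $v$ and $Q$ is adjacent to $P$, then $\varphi P$ and $\varphi Q$ are joined by a path with positions in $B(g(v),R)$.
\end{itemize}

\subsection{The index of a branch}
Call $U \subset Y$ a \textbf{branch} if $Y \setminus U$ is non-empty and connected. For example, each component of the complement of a non-empty connected set is a branch. Put
\[ U^\circ = \{ y \in Y' \mid d(y, g(Y \setminus U)) > R \}. \]
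Suppose that $c$ and $\tilde c$ agree on $U$, and that $v, \tilde v \notin U$. By Lemma~\ref{lem:distance}\eqref{item:hull}, $(c,v)$ and $(\tilde c, \tilde v)$ are joined by a path with positions outside $U$. Their images are then joined by a path with positions outside $U^\circ$, so the configurations of these images agree on $U^\circ$. This justifies the following definition.

\begin{definition}
Let $\Phi_U : C_n(U) \to C_m(U^\circ)$ send $c|_U$ to the restriction to $U^\circ$ of the configuration of $\varphi(c,v)$, for any $v \notin U$. The \textbf{index} of $U$ at $\gamma \in C_m(U^\circ)$ is the number of lifts $i_U(\gamma) = |\Phi_U^{-1}(\gamma)|$.
\end{definition}

If $V \subset U$ are branches, then $V^\circ \subset U^\circ$ and
\begin{equation}\label{eq:nested}
\Phi_U(c)|_{V^\circ} = \Phi_V(c|_V) \quad \text{for all } c \in C_n(U).
\end{equation}
The indices of the branches around a finite set satisfy a balance condition, with an error that does not grow with the set.

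\begin{lemma}\label{lem:balance}
There are $r_0, M = O(1)$ with the following property. Let $A \subset Y$ be a finite connected set containing a ball of radius $r_0$, let $U_1, \ldots, U_k$ be the components of $Y \setminus A$, and put $A' = Y' \setminus \bigcup U_l^\circ$. Then $|A'| = O(|A|)$, and for all $\gamma_l \in C_m(U_l^\circ)$,
\[ M^{-1} m^{|A'|} \leq n^{|A|} \prod_{l=1}^k i_{U_l}(\gamma_l) \leq M m^{|A'|}. \]
\end{lemma}
\begin{proof}
Given $y \in Y'$, pick $x$ with $d(y,g(x)) \leq R$. If $y \in U_l^\circ$ then $x \in U_l$, so the sets $U_l^\circ$ are disjoint. If $y \in A'$ and $x \in U_l$, then $y$ is also within $R$ of some $g(x')$ with $x' \notin U_l$. Then $d(x,x') = O(1)$, so $x$ is within $O(1)$ of $A$. Thus $A'$ lies within $O(1)$ of $g(A)$, and $|A'| = O(|A|)$.

Let $B(v,r_0) \subset A$, and let $f(c) \in C_m(Y')$ be the configuration of $\varphi(c,v)$. Put
\[ E' = \{ c' \in C_m(Y') \mid c'|_{U_l^\circ} = \gamma_l \text{ for all } l \} \quad\text{and}\quad E = f^{-1}(E'). \]
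Then $|E'| = m^{|A'|}$, and $E = C_n(A) \times \prod_l \Phi_{U_l}^{-1}(\gamma_l)$. We must compare $|E|$ and $|E'|$.

If $f(c) = f(\tilde c)$ then $d(\varphi(c,v), \varphi(\tilde c,v)) \leq 2R$, so $d((c,v),(\tilde c,v)) = O(1)$. Hence the fibres of $f$ have size $O(1)$, and $|E| = O(|E'|)$.

Conversely let $c' \in E'$ and write $\psi(c',g(v)) = (c,w)$. Then $d(v,w) = O(1)$, so $\varphi(c,v)$ is within some $R_1 = O(1)$ of $(c',g(v))$, where $R_1$ does not depend on $r_0$. Therefore $f(c)$ and $c'$ agree outside $B(g(v),R_1)$. Choose $r_0$ so that $d(g(x),g(v)) \leq R_1 + R$ implies $d(x,v) \leq r_0$. Then $B(g(v),R_1) \subset A'$, and so $c \in E$. Since $c'$ is determined by $c$ and by its values on $B(g(v),R_1)$, we get $|E'| = O(|E|)$.
\end{proof}

In particular the indices of the branches $U_l$ are positive integers.

\subsection{A branch of constant index}
Over $\ZZ$ one finds a region of constant multiplicity by a maximum principle, as in Cooper's appendix to \cite{FM98}. Here it comes from the supply of disjoint branches.

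\begin{lemma}\label{lem:constant}
Some infinite component $U$ of the complement of a ball in $Y$ has constant index $i_U$.
\end{lemma}
\begin{proof}
Fix $r_1 \geq r_0$ such that the complement of a ball of radius $r_1$ has at least two infinite components. By Lemma~\ref{lem:balance} there is $M_1$ such that $1 \leq i_U \leq M_1$ for every component $U$ of the complement of any ball of radius $r_1$. Choose $k$ with $(1 + 1/M_1)^k > M^2$.

Since $Y$ has infinitely many ends, there is a ball $A_0$ of radius at least $r_0$ whose complement has $k$ distinct infinite components $V_1, \ldots, V_k$. Choose a ball $B_l \subset V_l$ of radius $r_1$. The connected set $Y \setminus V_l$ lies in one component of $Y \setminus B_l$. Let $U_l \subset V_l$ be another infinite component.

Let $A$ be the union of $A_0$, of the balls $B_l$, and of a shortest path from $A_0$ to each $B_l$. The path to $B_l$ lies in $A_0 \cup V_l$ and avoids $U_l$. So $A$ is finite and connected, and $U_1, \ldots, U_k$ are among the components of $Y \setminus A$. Apply Lemma~\ref{lem:balance} twice, once with configurations maximizing each $i_{U_l}$ and once with configurations minimizing them, keeping the same choices on the other components. This gives
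\[ \prod_{l=1}^k \frac{\max i_{U_l}}{\min i_{U_l}} \leq M^2. \]
Each non-constant $i_{U_l}$ contributes a factor of at least $1 + 1/M_1$. By the choice of $k$, one of them is constant.
\end{proof}

We finish with a divisibility argument, which takes the place of the one used in \cite{GT24} for quasi-isometries preserving cosets.

\begin{prop}\label{prop:primes}
If $H, H'$ have infinitely many ends and $L_n(Y)$ is quasi-isometric to $L_m(Y')$, then every prime dividing $n$ divides $m$.
\end{prop}
\begin{proof}
Let $U$ be given by Lemma~\ref{lem:constant}, and let $\mu \geq 1$ be its constant index. Let $B$ be a ball meeting $Y \setminus U$. Put $D = U \cap B$ and $V = U \setminus B$, so that $V$ is a branch. The set $D' = U^\circ \setminus V^\circ$ lies within $R$ of $g(D)$, and is therefore finite.

Count the elements $c \in C_n(U)$ such that $\Phi_U(c)$ vanishes on $V^\circ$. There are $m^{|D'|}$ possible values of $\Phi_U(c)$, and each has $\mu$ lifts. On the other hand, by \eqref{eq:nested}, the condition says that $\Phi_V(c|_V) = 0$ and leaves $c|_D$ free. Hence
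\[ \mu \, m^{|D'|} = n^{|D|} \, i_V(0). \]
If a prime $p$ divided $n$ but not $m$, then $p^{|D|}$ would divide $\mu$. Since $U$ is infinite, $|D|$ can be made arbitrarily large, and this is impossible.
\end{proof}

\end{document}
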